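\documentclass[a4paper,reqno,11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\gen}{\mathbf{s}}
\newcommand{\alg}{\C\text{-}\mathrm{alg}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\bs}{{\tiny $\blacksquare$}}

\title{\bf Regular maps into even-dimensional spheres}
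\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the algebraic cycles of the complexification of a compact nonsingular real algebraic variety of dimension $2m$ determine the degrees of its regular maps into the $2m$-sphere up to a bounded power of $2$, and determine them exactly when $2m+2$ is a power of $2$. As a consequence, we prove a conjecture of Bochnak and Kucharz, previously known in dimension four: if a closed oriented manifold has a nonzero Pontryagin number, then each of its algebraic models has a regular map of nonzero degree onto the sphere.

\vspace{.5em}

\noindent \emph{2020 MSC:} Primary 14P25; Secondary 14P05; 14C25; 57R20; 30G35

\noindent \emph{Keywords:} Regular maps; Spheres; Algebraic cycles; Pontryagin numbers; Stem functions; Pfister forms
\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

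\section{Introduction}

Algebraic maps with values in the unit sphere $\sph^n$ have been studied since the papers of Wood \cite{Wood} and Loday \cite{Loday} on polynomial maps. The theory of regular maps from an arbitrary real algebraic variety $X$ into $\sph^n$ was developed by Bochnak and Kucharz in \cite{BK87a,BK87b,BK88}. In \cite{BK22} they proved that a map into $\sph^n$ is a limit of regular maps as soon as it is homotopic to one. What remains to be understood is which homotopy classes contain a regular map.

Suppose that $X$ is compact, connected, oriented and nonsingular, of dimension $n$. The question is then to find the set $\Deg(X)$ of the degrees of the regular maps $X\to\sph^n$. If $n$ is odd, this set is $\Z$ or $2\Z$, see \cite[Theorem~1.8]{BK22}. If $n=2m$ is even, there is a strong obstruction: $\Deg(X)$ is contained in the group $\Alg(X)\subset\Z$ of the intersection numbers of $X$ with the algebraic cycles of codimension $m$ of its complexification, and this group is often zero \cite{BK88}. The general existence theorems concern $\sph^2$ and $\sph^4$. They rest on the fact that these spheres are the complex and the quaternionic projective lines, so that maps can be produced from line bundles. In higher dimensions, maps have been constructed on special varieties. For products of two spheres, new constructions and new obstructions to degree one were recently found by Banecki \cite{Banecki}.

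A test for the existence problem is given by characteristic classes. Let $\Sigma$ be a compact connected oriented smooth manifold of dimension $4k$. If $\Sigma\sqcup\Sigma$ is an oriented boundary, then $\Sigma$ has an algebraic model $X$ with $\Deg(X)=\{0\}$, see \cite[Theorem~1.10]{BK22}. Bochnak and Kucharz conjectured the converse \cite[Conjecture~3]{BK22}:
\begin{quote}
\emph{If $\Deg(X)=\{0\}$ for some algebraic model $X$ of $\Sigma$, then $\Sigma\sqcup\Sigma$ is an oriented boundary.}
\end{quote}
They had proved the case $k=1$ in \cite{BK88}, where six times the signature is shown to be a degree. To our knowledge, the conjecture has remained open for every $k\geq2$.

In this paper we prove the conjecture for all $k$, as a consequence of a general existence theorem. Let $\alpha(j)$ be the number of ones in the binary expansion of $j$, and set
\begin{equation}\label{eq:nu}
\nu(m):=
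\begin{cases}
2\alpha(m+1)-2 & \text{if $m$ is odd,}\\
2\alpha(m+1)-3 & \text{if $m$ is even.}
\end{cases}
\end{equation}
We show that, for every $X$ as above of dimension $2m$,
\[
\Deg(X)=2^j\Alg(X)\quad\text{for some $j\in\{0,\ldots,\nu(m)\}$.}
\]
The factor $2^{\nu(m)}$ is at most $(m+2)^2/4$. It equals $1$ in dimensions $2,6,14,30,\ldots$ and $2$ in dimensions $4,8,16,32,\ldots$ For varieties of arbitrary dimension, we prove that the obstruction coming from algebraic cycles is the only one, provided that we allow composition with a self-map of $\sph^{2m}$ of nonzero degree. Our method adapts the stem functions of several variables of Ghiloni and Perotti \cite{GP}.

The paper is arranged as follows. The rest of the Introduction fixes the notation, lists the known results we use, explains the role of stem functions and illustrates our theorems, without proofs, in the first three cases. In Section~\ref{sec:slice} we define \emph{stem functions} and \emph{slice maps} on spheres, and we show that slice maps remove certain square roots. Combining this with Pfister's matrices, we construct a regular map of degree $2^{\nu(m)}$ from the complex affine quadric to the real sphere (Theorem~\ref{thm:rho}). Section~\ref{sec:regular} contains the applications. We move algebraic cycles into general position with respect to $X$ and turn them into maps to the complex quadric. We then deduce the description of the degrees (Theorem~\ref{thm:main}), the conjecture (Theorem~\ref{thm:conjecture}) and the result in arbitrary dimension (Theorem~\ref{thm:rational}).

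\subsection{Preliminaries}\label{sec:prelim}

We use the language of \cite{BCR}. A \emph{real algebraic variety} is, up to isomorphism, an algebraic subset of some $\R^\ell$. A function on a Zariski open subset $U$ of such a set is \emph{regular} if it is a quotient of two polynomials whose denominator has no zero in $U$. Regularity is a Zariski local property. When we speak of regular maps, $\C^\ell$ is regarded as $\R^{2\ell}$, so that complex conjugation is regular. An \emph{algebraic model} of a compact smooth manifold is a nonsingular real algebraic variety diffeomorphic to it. Manifolds have no boundary.

Let $X$ be a compact nonsingular real algebraic variety. Choose a nonsingular affine complex variety $V$, defined over $\R$ and of pure dimension $\dim X$, whose set of real points is $X$. If $Z$ is an algebraic cycle of codimension $m$ on $V$, not necessarily defined over $\R$, we write $|Z|$ for its support and $[Z]_X\in H^{2m}(X;\Z)$ for the restriction to $X$ of its cohomology class. These classes form a subgroup
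\[
H^{2m}_{\alg}(X;\Z)\subset H^{2m}(X;\Z),
\]
which does not depend on $V$, see \cite{BBK}. A projective complexification gives the same group, because cycles extend to it by taking closures.

We shall use the following known facts.
\begin{itemize}
\item[(F1)] A continuous map from a real algebraic variety into $\sph^n$ can be approximated by regular maps in the $\mathscr{C}^0$ topology if and only if it is homotopic to a regular map. On a nonsingular variety, the same holds for smooth maps and the $\mathscr{C}^\infty$ topology \cite[Corollary~1.5]{BK22}.
\item[(F2)] For nonsingular complex varieties, the cycle map $CH^*(V)\to H^{2*}(V;\Z)$ preserves products, pull-backs and Chern classes. The Chern character $K_0(V)\otimes\Q\to CH^*(V)\otimes\Q$ is an isomorphism \cite[Chapter~19 and Example~15.2.16]{Fulton}.
\item[(F3)] Call a complex vector bundle on a compact real algebraic variety \emph{algebraic} if it is the image of an idempotent matrix of complex-valued regular functions. Its continuous sections are uniform limits of regular sections. A topological bundle which is stably equivalent to an algebraic bundle is isomorphic to an algebraic bundle \cite[Sections~12.3 and~12.6]{BCR}.
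\item[(F4)] A compact oriented manifold is an oriented boundary if and only if its Pontryagin numbers and its Stiefel--Whitney numbers vanish \cite{Wall}.
\end{itemize}

Let $m\geq1$. We write
\[
\sph^{2m}=\{(t,x)\in\R\times\C^m: t^2+|x|^2=1\},\qquad N:=(1,0).
\]
We orient the sphere by means of the chart $x$ at $N$, and denote by $\gen$ the positive generator of $H^{2m}(\sph^{2m};\Z)$. Given $z,w\in\C^\ell$, we set $z\cdot w:=\sum_iz_iw_i$. Consider the \emph{complex affine quadric} $Q$ and its subvariety $\Lambda$ defined by
\[
Q:=\{(u,z,w)\in\C\times\C^m\times\C^m: u(1-u)=z\cdot w\},\qquad \Lambda:=\{u=0,\ z=0\}.
\]
We embed $\sph^{2m}$ in $Q$ by $(t,x)\mapsto\frac12(1-t,x,\overline{x})$. An affine change of coordinates identifies $Q$ with $\{\zeta\in\C^{2m+1}:\zeta\cdot\zeta=1\}$, and $\sph^{2m}$ with the set of its real points. In particular, $\sph^{2m}$ is a deformation retract of $Q$.

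Near $\Lambda$, the functions $(z,w)$ are holomorphic coordinates on $Q$, and $\Lambda$ has equation $z=0$. Let $\kappa\in H^{2m}(Q;\Z)$ be the class of $\Lambda$. Since $\Lambda$ meets $\sph^{2m}$ only at $N$, transversally and positively, we have
\begin{equation}\label{eq:kappa}
\kappa|_{\sph^{2m}}=\gen.
\end{equation}
A regular map $f:X\to\sph^{2m}$ extends to a morphism $V\to Q$, after removing from $V$ the zeros of its denominators. Thus \eqref{eq:kappa} and (F2) give the known obstruction:
\begin{equation}\label{eq:obstruction}
f^*(\gen)\in H^{2m}_{\alg}(X;\Z)\quad\text{for every regular map $f:X\to\sph^{2m}$.}
\end{equation}
If $X$ is connected and oriented, of dimension $2m$, then $\Alg(X)$ is the image of $H^{2m}_{\alg}(X;\Z)$ under evaluation on the fundamental class.

\subsection{Stem functions and square roots}

In \cite{GP}, each hypercomplex variable is written as $x_h=\alpha_h+J_h\beta_h$, with $J_h$ an imaginary unit. A slice function is a sum of ordered products of the units $J_h$, whose coefficients are the components of a stem function of the real variables $\alpha_h,\beta_h$. Each component is even or odd in each $\beta_h$ separately. The number $\beta_h$ is a square root, and it does not depend smoothly on $x_h$. The parity conditions make all these square roots cancel, and this is how the smoothness of slice functions is proved in \cite[Section~2.4]{GP}.

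Square roots are also the difficulty in our problem. Suppose that we look for a map into $\sph^{2m}$ with a prescribed fiber over $N$. The fiber has a global equation $D=0$, with $D\geq0$, and equations $v_1=0,\ldots,v_b=0$ valid only in a neighborhood. If $D$ were equal to $\sum_h|v_h|^2$, the stereographic projection would give a regular map. In general one only has
\[
\textstyle D=\sum_hd_h|v_h|^2
\]
with positive regular weights $d_h$, and the resulting map involves the functions $\sqrt{d_h}$. We shall compose it with a self-map of the sphere induced by a stem function which is even in the corresponding variables. Each square root removed in this way doubles the degree.

\subsection{Regular maps into $\sph^4$, $\sph^6$ and $\sph^8$}

These three cases already display the features of the general theory. In this subsection, $X$ is a compact connected oriented nonsingular real algebraic variety. The statements are special cases of those proved later.

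\paragraph{Dimension four.}
Here one square root has to be removed. This is done by the following self-map of $\sph^4\subset\R\times\C\times\C$, which has degree $2$ and is even in $x_2$:
\[
(t,x_1,x_2)\longmapsto\frac{(2t,\,2x_1,\,x_2^2)}{2-|x_2|^2}.
\]
We obtain $2\Alg(X)\subset\Deg(X)$. The Pontryagin number of $X$ is three times the signature, so we recover the degree found in \cite{BK88}, without using quaternionic line bundles.

\paragraph{Dimension six.}
Here no square root is left.

\begin{proposition}
If $\dim X=6$, a smooth map $X\to\sph^6$ can be approximated by regular maps if and only if its degree belongs to $\Alg(X)$.
\end{proposition}

In this dimension, the conclusion of Theorem~\ref{thm:rho} can be checked by hand. A point of $Q$ can be written as $a+ib$, with $a,b\in\R^7$ orthogonal and $|a|^2=1+|b|^2$. If $\times$ is the cross product of imaginary octonions, then $a+ib\mapsto|a|^{-2}(a+a\times b)$ is a regular retraction of $Q$ onto $\sph^6$.

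\paragraph{Dimension eight.}
This is the first new case of the conjecture.

\begin{proposition}
If $\dim X=8$, then $\Deg(X)$ is either $\Alg(X)$ or $2\Alg(X)$. It contains $2p_1^2[X]$ and $2p_2[X]$.
\end{proposition}

For instance, the quaternionic projective plane has $p_1^2=4$ and $p_2=7$. Hence, on each of its algebraic models, every smooth map of even degree into $\sph^8$ is a limit of regular maps.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Slice maps of spheres}\label{sec:slice}

\subsection{Basic definitions}\label{sec:basic}

\begin{assumption}
In Sections \ref{sec:basic} and \ref{sec:roots}, we fix positive integers $m_1,\ldots,m_b$ with sum $m$. We write the points of $\sph^{2m}$ as $(t,x_1,\ldots,x_b)$, with $x_h\in\C^{m_h}$.
\end{assumption}

For each $\ell\geq1$, let $e$ be the first vector of the standard basis of $\C^\ell$, and let $\langle\cdot,\cdot\rangle_\R$ be the Euclidean scalar product of $\C^\ell=\R^{2\ell}$. We use the classical squaring map
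\[
\Phi:\C^\ell\to\C^\ell,\qquad \Phi(x):=2\langle x,e\rangle_\R\,x-|x|^2e.
\]
For $\ell=1$, it is the map $x\mapsto x^2$.

\begin{lemma}\label{lem:Phi}
We have $|\Phi(x)|=|x|^2$ and $\Phi(cx)=c^2\Phi(x)$ for all $x\in\C^\ell$ and $c\in\R$. The local degree of $\Phi$ at the origin is $2$.
\end{lemma}
\begin{proof}
The two identities follow by direct computation. The first one shows that $\Phi$ is proper and vanishes only at the origin, so the local degree can be computed at any regular value. If $\Phi(x)=e$, then $|x|=1$ and $\langle x,e\rangle_\R\,x=e$, that is, $x=\pm e$. The differential of $\Phi$ at $\pm e$ is $\pm2$ times the identity. Both determinants are positive, because the real dimension is even.
\end{proof}

Write the points of $\sph^b$ as $(t,\beta_1,\ldots,\beta_b)$, and define
\[
P:=\{(t,r_1,\ldots,r_b)\in\R^{b+1}: r_1\geq0,\ldots,r_b\geq0,\ t^2+r_1+\ldots+r_b=1\}.
\]

\begin{definition}\label{def:stem}
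A map $F=(F_0,\ldots,F_b):\sph^b\to\sph^b$ is called a \emph{stem function} if there exist real rational functions $G_0,\ldots,G_b$, with denominators nowhere zero on $P$, such that
\[
F_0=G_0,\qquad F_1=\beta_1G_1,\qquad F_h=\beta_h^2G_h\quad\text{for $h\in\{2,\ldots,b\}$,}
\]
where the $G_h$ are evaluated at $(t,\beta_1^2,\ldots,\beta_b^2)$. The \emph{slice map} $\I(F):\sph^{2m}\to\sph^{2m}$ \emph{induced by $F$} is defined by
\[
\I(F)(t,\beta_1J_1,\ldots,\beta_bJ_b):=\big(F_0,\,F_1J_1,\,F_2\Phi(J_2),\ldots,F_b\Phi(J_b)\big),
\]
where $J_h$ is a unit vector of $\C^{m_h}$ and $F$ is evaluated at $(t,\beta_1,\ldots,\beta_b)$. \bs
\end{definition}

Thus $F_1$ is odd in $\beta_1$, and in all other cases $F_h$ is even in $\beta_k$. The definition does not depend on the choice of the pairs $(\beta_h,J_h)$. Indeed, by Lemma~\ref{lem:Phi},
\begin{equation}\label{eq:slice}
\I(F)(t,x_1,\ldots,x_b)=\big(G_0,\,G_1x_1,\,G_2\Phi(x_2),\ldots,G_b\Phi(x_b)\big),
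\end{equation}
where the $G_h$ are evaluated at $(t,|x_1|^2,\ldots,|x_b|^2)$. The values lie in $\sph^{2m}$, because $|F|=1$ and each $\Phi(J_h)$ is a unit vector.

Spheres have regular self-maps of every degree \cite{BK87b}. What we need is such a map having the symmetries of a slice map.

\begin{proposition}\label{prop:stem}
There exists a stem function $F$ such that $\I(F)$ has degree $2^{b-1}$.
\end{proposition}
\begin{proof}
Define rational functions $\mu_1,\ldots,\mu_b$ recursively by
\[
\mu_1:=1,\qquad \mu_h:=\mu_{h-1}-\frac{r_h}{2\mu_{h-1}}\quad\text{for $h\in\{2,\ldots,b\}$.}
\]
We claim that each $\mu_h$ is defined and positive on $P$, and that
\begin{equation}\label{eq:mu}
\mu_h^2=1-\sum_{k=2}^hr_k+\sum_{k=2}^h\frac{r_k^2}{4\mu_{k-1}^2}.
\end{equation}
This is clear for $h=1$. If it holds for $h-1$, then on $P$ we have $r_h\leq1-\sum_{k=2}^{h-1}r_k\leq\mu_{h-1}^2$, and hence $\mu_h\geq\mu_{h-1}/2>0$. Squaring the definition of $\mu_h$, we get \eqref{eq:mu} for $h$. The claim is proved.

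Now set
\[
G_0:=\frac{t}{\mu_b},\qquad G_1:=\frac1{\mu_b},\qquad G_h:=\frac1{2\mu_{h-1}\mu_b}\quad\text{for $h\in\{2,\ldots,b\}$.}
\]
On $P$ we have $1-\sum_{k=2}^br_k=t^2+r_1$. Therefore \eqref{eq:mu}, with $h=b$, reads
\[
\textstyle G_0^2+r_1G_1^2+\sum_{h=2}^br_h^2G_h^2=1.
\]
Hence the functions $G_h$ define a stem function $F$.

Consider the self-map $\Theta(t,x):=(t,x_1,\Phi(x_2),\ldots,\Phi(x_b))$ of $\R\times\C^m$. By \eqref{eq:slice}, each of the $b+1$ blocks of $\I(F)$ is a positive multiple of the corresponding block of $\Theta$. The linear homotopy between $\I(F)$ and $\Theta|_{\sph^{2m}}$ thus avoids the origin. It follows that the degree of $\I(F)$ is the local degree of $\Theta$ at the origin. Since $\Theta$ is a product map, this is $2^{b-1}$ by Lemma~\ref{lem:Phi}.
\end{proof}

\subsection{Removal of square roots}\label{sec:roots}

In the next proof we clear denominators by rescaling a variable, a device familiar from Quillen's patching argument \cite{Quillen}.

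\begin{proposition}\label{prop:roots}
Let $Y$ be a real algebraic variety, let $U$ be a Zariski open subset of $Y$, and let $D:Y\to\R$ be a nonnegative regular function with $D^{-1}(0)\subset U$. Suppose that
\[
\textstyle D=\sum_{h=1}^bd_h|v_h|^2\quad\text{on $U$,}
\]
where $v_h:U\to\C^{m_h}$ are regular maps and $d_h:U\to\R$ are positive regular functions. Then there exists a continuous map $\gamma:Y\to\sph^{2m}$ with the following properties.
\begin{itemize}
\item[$(\mathrm{i})$] $\gamma^{-1}(N)=D^{-1}(0)$.
\item[$(\mathrm{ii})$] On $U$, the $\C^m$-component of $\gamma$ is $(c_1v_1,\ldots,c_bv_b)$, for some positive continuous functions $c_1,\ldots,c_b$.
\item[$(\mathrm{iii})$] For every stem function $F$, the map $\I(F)\circ\gamma$ is regular on the whole of $Y$.
\end{itemize}
\end{proposition}
\begin{proof}
Write $d_1$ and all the real components of the maps $d_1v_h$ and $d_hv_h$ as quotients of polynomials, with denominators nowhere zero on $U$. Let $R$ be the product of these denominators, let $\theta$ be a polynomial whose zero set in $Y$ is $Y\setminus U$, and set $\tau:=\theta^2R^2$. Then $\tau$ is positive on $U$. Moreover $\tau$, $\tau d_1$, $\tau d_1v_h$ and $\tau d_hv_h$, extended by zero outside $U$, are regular on $Y$.

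The function $\tau^2d_1+D$ is therefore regular on $Y$. It is positive everywhere, because its first term is positive on $U$ and its second term is positive outside $U$. Define the following regular maps on $Y$:
\[
t:=\frac{\tau^2d_1-D}{\tau^2d_1+D},\qquad
y_h:=\frac{2\tau d_1v_h}{\tau^2d_1+D},\qquad
y'_h:=\frac{2\tau d_hv_h}{\tau^2d_1+D}.
\]
Outside $U$, we have $t=-1$ and $y_h=y_h'=0$. Set $x_h:=\sqrt{d_h/d_1}\;y_h$ on $U$, and $x_h:=0$ outside $U$. On $U$ it holds
\[
t^2+\sum_{h=1}^b|x_h|^2=\frac{(\tau^2d_1-D)^2+4\tau^2d_1D}{(\tau^2d_1+D)^2}=1,
\]
and the left-hand side equals $1$ outside $U$ as well. Hence $\gamma:=(t,x_1,\ldots,x_b)$ takes values in $\sph^{2m}$. It is continuous on $U$. It is also continuous at the points of $Y\setminus U$, because $t$ is continuous and $\sum_h|x_h|^2=1-t^2$. Properties (i) and (ii) can be read from the formulas.

Finally, the following identities hold on $U$ by computation, and outside $U$ because both sides vanish:
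\[
x_1=y_1,\qquad |x_h|^2=\langle y'_h,y_h\rangle_\R,\qquad
\Phi(x_h)=2\langle y'_h,e\rangle_\R\,y_h-\langle y'_h,y_h\rangle_\R\,e.
\]
Thus $t$, $x_1$, $|x_h|^2$ and $\Phi(x_h)$ are regular on $Y$. The regular map $(t,|x_1|^2,\ldots,|x_b|^2)$ takes values in $P$, where the denominators of the $G_h$ have no zeros. Now (iii) follows from \eqref{eq:slice}.
\end{proof}

\subsection{Hermitian forms on hyperplanes}

To keep the degree small, we need to diagonalize a Hermitian form with few distinct weights. The tool is the Hermitian version of Pfister's matrices \cite{Pfister}. We recall their construction, since we need to know where they are regular. Let $T_\ell:=(\C\setminus\{0\})^\ell$, a Zariski open subset of $\R^{2\ell}$, and let $A^*$ denote the conjugate transpose of a matrix $A$.

\begin{lemma}\label{lem:pfister}
If $\ell$ is a power of $2$, there exists a regular map $C$ from $T_\ell$ to the complex $\ell\times\ell$ matrices such that $C(\xi)$ has first row $\xi$ and $C(\xi)C(\xi)^*=C(\xi)^*C(\xi)=|\xi|^2I$.
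\end{lemma}
\begin{proof}
For $\ell=1$ take $C(\xi):=\xi$. Suppose that $C$ is defined on $T_\ell$. Given $\xi=(\xi',\xi'')\in T_\ell\times T_\ell$, set $A:=C(\xi')$, $B:=C(\xi'')$ and
\[
C(\xi):=\begin{pmatrix}A&B\\-B^*&|\xi''|^{-2}B^*A^*B\end{pmatrix}.
\]
The upper right block of $C(\xi)C(\xi)^*$ is $-AB+|\xi''|^{-2}BB^*AB=0$. Both diagonal blocks are equal to $(|\xi'|^2+|\xi''|^2)I$.
\end{proof}

\begin{proposition}\label{prop:hyperplane}
Let $m\geq1$ and $b:=\nu(m)+1$. There exist positive integers $m_1,\ldots,m_b$ with sum $m$, positive regular functions $\delta_1,\ldots,\delta_b$ on $T_{m+1}$, and complex linear maps $L_h(\xi):\C^{m+1}\to\C^{m_h}$ depending regularly on $\xi\in T_{m+1}$, such that
\begin{equation}\label{eq:hyperplane}
|p|^2=\sum_{h=1}^b\delta_h(\xi)\,|L_h(\xi)p|^2\quad\text{whenever $\xi\cdot p=0$.}
\end{equation}
In particular, $L(\xi):=(L_1(\xi),\ldots,L_b(\xi))$ maps the hyperplane $\{\xi\cdot p=0\}$ isomorphically onto $\C^m$.
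\end{proposition}
\begin{proof}
Let $k:=\alpha(m+1)$, and write $m+1=\ell_1+\ldots+\ell_k$ as a sum of distinct powers of $2$. Split $\xi=(\xi^{(1)},\ldots,\xi^{(k)})$ and $p=(p^{(1)},\ldots,p^{(k)})$ accordingly. Set $a_i:=|\xi^{(i)}|^2$ and
\[
(q_i,q_i'):=C(\xi^{(i)})\,p^{(i)}\in\C\times\C^{\ell_i-1}.
\]
By Lemma~\ref{lem:pfister}, we have $q_i=\xi^{(i)}\cdot p^{(i)}$ and $a_i|p^{(i)}|^2=|q_i|^2+|q_i'|^2$.

Let $A_i:=a_1+\ldots+a_i$ and $S_i:=q_1+\ldots+q_i$. Expanding the squares, we see that
\[
\frac{|S_i|^2}{A_i}+\frac{|q_{i+1}|^2}{a_{i+1}}
=\frac{|S_{i+1}|^2}{A_{i+1}}+\frac{|a_{i+1}S_i-A_iq_{i+1}|^2}{A_i\,a_{i+1}A_{i+1}}
\]
for $i\in\{1,\ldots,k-1\}$. Add these identities. If $\xi\cdot p=0$, then $S_k=0$, and we obtain
\[
|p|^2=\sum_{i=1}^k\frac{|q_i'|^2}{a_i}+\sum_{i=1}^{k-1}\frac{|a_{i+1}S_i-A_iq_{i+1}|^2}{A_i\,a_{i+1}A_{i+1}}.
\]
This has the form \eqref{eq:hyperplane}, and the sizes of the blocks add up to $\sum_i(\ell_i-1)+(k-1)=m$. If $m$ is odd, there are $2k-1$ blocks. If $m$ is even, exactly one $\ell_i$ equals $1$; the corresponding $q_i'$ is absent, and there are $2k-2$ blocks. By \eqref{eq:nu}, their number is $\nu(m)+1$ in both cases. The last assertion holds because \eqref{eq:hyperplane} forces $L(\xi)$ to be injective on the hyperplane.
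\end{proof}

\subsection{From the complex quadric to the real sphere}

We can now prove the result on which all the applications rest. In it, $Q$ is regarded as a real algebraic subset of $\R^{4m+2}$.

\begin{theorem}\label{thm:rho}
For every $m\geq1$, there exists a regular map $\rho:Q\to\sph^{2m}$ whose restriction to $\sph^{2m}$ has degree $2^{\nu(m)}$. Equivalently, $\rho^*(\gen)=2^{\nu(m)}\kappa$.
\end{theorem}
\begin{proof}
Choose a real orthogonal matrix $O$ of order $m+1$ whose first column is $(m+1)^{-1/2}(1,\ldots,1)$. It preserves both the norm and the bilinear product of $\C^{m+1}$. Define the following regular maps on $Q$:
\[
\lambda:=(m+1)(1+|w|^2),\qquad p:=O(u,\lambda z),\qquad \xi:=O(u-1,\lambda^{-1}w).
\]
The equation of $Q$ gives $\xi\cdot p=u(u-1)+z\cdot w=0$. The function $D:=|p|^2$ is regular and nonnegative, and its zero set is $\Lambda$.

Let $U:=\xi^{-1}(T_{m+1})$, a Zariski open subset of the real variety $Q$. At a point of $\Lambda$, the distance between $\xi$ and $-(m+1)^{-1/2}(1,\ldots,1)$ is
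\[
\lambda^{-1}|w|\leq\tfrac12(m+1)^{-1}<(m+1)^{-1/2}.
\]
Hence no coordinate of $\xi$ vanishes there, and $\Lambda\subset U$.

With the notation of Proposition~\ref{prop:hyperplane}, set $v_h:=L_h(\xi)p$ and $d_h:=\delta_h(\xi)$ on $U$. Then $D=\sum_{h=1}^bd_h|v_h|^2$ on $U$, with $b=\nu(m)+1$. Let $\gamma:Q\to\sph^{2m}$ be given by Proposition~\ref{prop:roots}, and let $F$ be the stem function of Proposition~\ref{prop:stem}. The map
\[
\rho:=\I(F)\circ\gamma
\]
is regular. Since $\I(F)$ has degree $2^{\nu(m)}$, it remains to show that $\gamma|_{\sph^{2m}}$ has degree $1$.

By Proposition~\ref{prop:roots}(i), the preimage of $N$ under $\gamma|_{\sph^{2m}}$ is $\Lambda\cap\sph^{2m}=\{N\}$. By Proposition~\ref{prop:roots}(ii), the degree is then the local degree at $N$ of $v:=L(\xi)p$, restricted to the sphere. On the sphere we have $u=(1-t)/2$ and $z=x/2$, and $u$ vanishes at $N$ together with its differential. In the chart $x$, the differential of $p$ at $N$ is therefore
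\[
x\longmapsto O\big(0,\tfrac12(m+1)x\big).
\]
This is a complex linear isomorphism of $\C^m$ onto the hyperplane $\{p':\xi(N)\cdot p'=0\}$, because $\xi(N)=O(-1,0)$. Since $p(N)=0$, the differential of $v$ at $N$ is the composition of this map with $L(\xi(N))$. By Proposition~\ref{prop:hyperplane}, it is a complex linear automorphism of $\C^m$. Hence the local degree is $1$.

The last assertion follows from \eqref{eq:kappa}, since $\sph^{2m}$ is a deformation retract of $Q$.
\end{proof}

If $m+1$ is a power of $2$, then $\nu(m)=0$ and $\rho|_{\sph^{2m}}$ is homotopic to the identity. Together with (F1), this gives:

\begin{corollary}\label{cor:rho}
Suppose that $m+1$ is a power of $2$, and let $X$ be any real algebraic variety. A continuous map $X\to\sph^{2m}$ can be approximated by regular maps if and only if, as a map into $Q$, it is homotopic to a regular map.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

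\section{Regular maps into spheres}\label{sec:regular}

\begin{assumption}\label{ass:X}
In Sections \ref{sec:moving} and \ref{sec:degrees}, $X$ is a compact nonsingular real algebraic variety of dimension $2m\geq2$, not necessarily connected or orientable. We fix a complexification $V$ as in Section~\ref{sec:prelim}, embedded as a closed subvariety of a complex affine space. All cycles are algebraic cycles of codimension $m$ on $V$.
\end{assumption}

\subsection{Algebraic cycles in general position}\label{sec:moving}

\begin{definition}
Let $Z$ be an effective cycle. A point $x\in|Z|\cap X$ is \emph{good for $Z$} if, near $x$, the cycle $Z$ is a complex submanifold counted with multiplicity one, and this submanifold is transverse to $X$ at $x$. We call $Z$ \emph{good} if all the points of $|Z|\cap X$ are good. \bs
\end{definition}

Good points are isolated in the semialgebraic set $|Z|\cap X$, so there are finitely many of them. The next lemma adapts the proof of Chow's moving lemma \cite[Section~11.4]{Fulton} to the real submanifold $X$. Dimensions of semialgebraic sets are real dimensions, and a set of negative dimension is empty.

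\begin{lemma}\label{lem:moving}
Let $Z$ be an irreducible subvariety of $V$ of codimension $m$, and let $S$ be a finite subset of $X$. There exists an effective cycle $Z'$ such that:
\begin{itemize}
\item[$(\mathrm{i})$] $[Z']_X=-[Z]_X$.
\item[$(\mathrm{ii})$] Every point of $(|Z'|\cap X)\setminus Z$ is good for $Z'$.
\item[$(\mathrm{iii})$] $|Z'|\cap S=\emptyset$ and $\dim(|Z'|\cap Z\cap X)\leq\dim(Z\cap X)-2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Pi$ be the complex vector space of the maps $\pi:V\to\C^{2m}$ given by polynomials of degree at most $2$. The values of an element of $\Pi$ at three distinct points can be prescribed arbitrarily, and so can its differential at one point. For $x\in X$, define
\[
\Pi_x:=\{\pi\in\Pi: d\pi_x \text{ is not invertible, or } \pi(x)\in\pi(Z\setminus\{x\})\}.
\]
We claim that almost every $\pi\in\Pi$ has the following properties.
\begin{itemize}
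\item[(a)] $\pi$ is a finite morphism.
\item[(b)] If $x\in X$, $y\in Z\setminus\{x\}$ and $\pi(x)=\pi(y)$, then $y$ is a nonsingular point of $Z$ and $d\pi_x(T_xX)\oplus d\pi_y(T_yZ)=\C^{2m}$.
\item[(c)] For each $x\in X$, there is at most one $y\in Z\setminus\{x\}$ with $\pi(x)=\pi(y)$.
\item[(d)] $\pi\notin\Pi_x$ for all $x\in S$, and the set $\{x\in Z\cap X:\pi\in\Pi_x\}$ has dimension at most $\dim(Z\cap X)-2$.
\end{itemize}

Property (a) is Noether normalization, applied to the second Veronese embedding of $V$. To prove (b), note that $(\pi,x,y)\mapsto\pi(x)-\pi(y)$ is a submersion in the variable $\pi$ when $x\neq y$. Decompose $Z$ into its nonsingular locus and finitely many complex manifolds of smaller dimension. By the parametric transversality theorem, for almost every $\pi$, the origin is a regular value of $(x,y)\mapsto\pi(x)-\pi(y)$, where $x\in X$ and $y\neq x$ ranges over any of these pieces. The target has real dimension $4m$. The source has real dimension $4m$ for the nonsingular locus, and less than $4m$ for the other pieces. This gives (b). Similarly, for distinct points $x\in X$ and $y,y'\in Z$, the equalities $\pi(x)=\pi(y)=\pi(y')$ impose $8m$ independent real conditions on $\pi$, while $(x,y,y')$ depends on $6m$ real parameters. This gives (c).

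The first condition in the definition of $\Pi_x$ defines a complex hypersurface of $\Pi$. The second one defines a constructible set of complex codimension at least $2m-m\geq1$. Hence $\Pi_x$ has real codimension at least $2$, and the semialgebraic set $\{(x,\pi):x\in Z\cap X,\ \pi\in\Pi_x\}$ has dimension at most $\dim_\R\Pi+\dim(Z\cap X)-2$. Looking at the general fiber of its projection to $\Pi$, we get (d). The claim is proved.

Fix such a $\pi$. It is a finite morphism between nonsingular varieties of the same pure dimension, so it is flat. The cycle
\[
Z':=\pi^*\pi_*Z-Z
\]
is effective, because $Z$ is a component of $\pi^{-1}(\pi(Z))$. Since $H^{2m}(\C^{2m};\Z)=0$, (F2) gives (i).

Let $x\in(|Z'|\cap X)\setminus Z$. Then $\pi(x)=\pi(y)$ for some $y\in Z$, which is unique by (c). By (b) and a count of dimensions, $\pi|_Z$ is an immersion at the nonsingular point $y$. As $\pi|_Z$ is proper, $\pi_*Z$ is, near $\pi(x)$, a submanifold counted with multiplicity one. Again by (b), the map $\pi|_X$, and hence $\pi$, is transverse to this submanifold at $x$. Since $Z'=\pi^*\pi_*Z$ near $x$, this proves (ii).

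By (d), in order to prove (iii) it suffices to show that $x\notin|Z'|$ whenever $x\in X$ and $\pi\notin\Pi_x$. If $x\notin Z$, then $\pi(x)\notin\pi(Z)$ and we are done. If $x\in Z$, then $x$ is the only point of $Z$ above $\pi(x)$, and $\pi$ is a local biholomorphism at $x$. By properness, $\pi^*\pi_*Z=Z$ in a neighborhood of $x$. Hence $x\notin|Z'|$ in this case too.
\end{proof}

\begin{proposition}\label{prop:good}
Every element of $H^{2m}_{\alg}(X;\Z)$ is the class of a good effective cycle.
\end{proposition}
\begin{proof}
Let $\mathcal{G}$ be the set of the classes $c$ with the following property: for every finite subset $S$ of $X$, there is a good effective cycle of class $c$ whose support avoids $S$. The sum of two good cycles having no common point in $X$ is good. Hence $\mathcal{G}$ contains $0$ and is closed under addition. It suffices to show that $\pm[Z]_X\in\mathcal{G}$ for every irreducible $Z$. We argue by induction on $\dim(Z\cap X)$.

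Suppose that $Z\cap X$ is finite. Then every cycle $Z'$ given by Lemma~\ref{lem:moving} is good, so $-[Z]_X\in\mathcal{G}$. Write one such cycle as $Z'=\sum_in_iZ'_i$, with $Z_i'$ irreducible and $n_i>0$. Each $Z'_i\cap X$ is finite, so $-[Z_i']_X\in\mathcal{G}$ by what we have just seen. Hence $[Z]_X=\sum_in_i(-[Z_i']_X)\in\mathcal{G}$.

Suppose now that $\dim(Z\cap X)\geq1$. By Lemma~\ref{lem:moving}, each component $Z_i'$ of $Z'$ satisfies
\[
\dim(Z'_i\cap X)\leq\max\{0,\dim(Z\cap X)-2\}<\dim(Z\cap X).
\]
By induction $\pm[Z_i']_X\in\mathcal{G}$ for all $i$, and therefore $\pm[Z]_X=\mp[Z']_X\in\mathcal{G}$.
\end{proof}

It is a standard fact in the theory of Euler class groups that local complete intersections with trivialized normal bundle give maps into the quadric $Q$, see \cite{AF}. Here is the version we need.

\begin{proposition}\label{prop:cycle-map}
For every $c\in H^{2m}_{\alg}(X;\Z)$, there exists a regular map $g:X\to Q$ such that $g^*(\kappa)=c$.
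\end{proposition}
\begin{proof}
By Proposition~\ref{prop:good}, we have $c=[Z]_X$ with $Z$ good. Let $M$ be the finite set $|Z|\cap X$. If $M$ is empty, then $c=0$ and a constant map will do. Assume that $M\neq\emptyset$.

Let $I=(f_1,\ldots,f_r)\subset\C[V]$ be the ideal of $|Z|$, and let $\mathfrak{m}_x$ be the maximal ideal of a point $x\in M$. Since $|Z|$ is nonsingular of codimension $m$ at $x$, the vector space $I/\mathfrak{m}_xI$ has dimension $m$. By the Chinese remainder theorem, there exist $z_1,\ldots,z_m\in I$ giving a basis of it for every $x\in M$. By Nakayama's lemma, they generate $I$ locally at each $x\in M$. Hence there exist $\chi_x\in\C[V]$ such that $\chi_x(x)\neq0$ and $\chi_xI\subset(z_1,\ldots,z_m)$.

Consider the following regular functions on $X$:
\[
\textstyle A:=\sum_{j=1}^r|f_j|^2,\qquad B:=\sum_{x\in M}|\chi_x|^2.
\]
The zero set of $A$ is $M$, where $B$ is positive. Thus $u:=A/(A+B)$ is regular on $X$, and its zero set is $M$. Moreover,
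\[
u(1-u)=(A+B)^{-2}\sum_{j,x}(\chi_xf_j)\,\overline{\chi_xf_j}.
\]
Since each $\chi_xf_j$ belongs to $(z_1,\ldots,z_m)$, there is a regular map $w:X\to\C^m$ such that $u(1-u)=z\cdot w$, where $z:=(z_1,\ldots,z_m)|_X$.

The map $g:=(u,z,w):X\to Q$ is regular, and $g^{-1}(\Lambda)=M$. At each $x\in M$, the differential $dz_x:T_xX\to\C^m$ is an isomorphism, because $X$ is transverse to $Z$. Hence $g$ is transverse to $\Lambda$. Both $g^*(\kappa)$ and $[Z]_X$ are therefore the class of the finite set $M$, co-oriented by $dz$.
\end{proof}

\subsection{The degrees of regular maps}\label{sec:degrees}

By Hopf's theorem, $f\mapsto f^*(\gen)$ is a bijection between the homotopy classes of maps $X\to\sph^{2m}$ and $H^{2m}(X;\Z)$.

\begin{definition}
We denote by $H^{2m}_{\reg}(X;\Z)$ the set of the classes $f^*(\gen)$, where $f$ ranges over the regular maps from $X$ to $\sph^{2m}$. \bs
\end{definition}

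We include a proof of the following elementary fact for completeness.

\begin{lemma}\label{lem:group}
The set $H^{2m}_{\reg}(X;\Z)$ is a subgroup of $H^{2m}(X;\Z)$.
\end{lemma}
\begin{proof}
Constant maps give $0$, and composition with a reflection changes the sign. Identify $\sph^{2m}$ with $\C^m\cup\{\infty\}$ by stereographic projection. The translations of $\C^m$ extend to a regular action of $\C^m$ on $\sph^{2m}$, which fixes $\infty$.

Let $f_1,f_2$ be regular maps. After composing them with rotations, we may assume by Sard's theorem that the sets $M_i:=f_i^{-1}(\infty)$ are finite and disjoint. Define $f$ as the translate of $f_1$ by $f_2$ on $X\setminus M_2$, and as the translate of $f_2$ by $f_1$ on $X\setminus M_1$. Then $f$ is regular and $f^{-1}(\infty)=M_1\cup M_2$. Near $M_i$, shrinking the translation to zero deforms $f$ into $f_i$ without changing the preimage of $\infty$. Hence $f$ and $f_i$ have the same local degrees at the points of $M_i$, and $f^*(\gen)=f_1^*(\gen)+f_2^*(\gen)$.
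\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a compact nonsingular real algebraic variety of dimension $2m$. Then
\[
2^{\nu(m)}H^{2m}_{\alg}(X;\Z)\subset H^{2m}_{\reg}(X;\Z)\subset H^{2m}_{\alg}(X;\Z).
\]
If $X$ is connected and oriented, then $\Deg(X)=2^j\Alg(X)$ for some $j\in\{0,\ldots,\nu(m)\}$. In particular, there exists a regular map $X\to\sph^{2m}$ of nonzero degree if and only if $H^{2m}_{\alg}(X;\Z)\neq0$.
\end{theorem}
\begin{proof}
The second inclusion is \eqref{eq:obstruction}. Let $c\in H^{2m}_{\alg}(X;\Z)$. Take $g$ as in Proposition~\ref{prop:cycle-map} and $\rho$ as in Theorem~\ref{thm:rho}. Then $\rho\circ g$ is regular, and
\[
(\rho\circ g)^*(\gen)=2^{\nu(m)}g^*(\kappa)=2^{\nu(m)}c.
\]
This proves the first inclusion. If $X$ is connected and oriented, Lemma~\ref{lem:group} shows that $\Deg(X)$ is a subgroup of the cyclic group $\Alg(X)$ containing $2^{\nu(m)}\Alg(X)$. The remaining assertions follow.
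\end{proof}

When $\nu(m)=0$, Theorem~\ref{thm:main}, Hopf's theorem and (F1) solve the approximation problem completely. The case $n=2$ of the next statement is due to Bochnak and Kucharz \cite{BK87a,BK88}.

\begin{corollary}\label{cor:exact}
Let $n=2^r-2$ with $r\geq2$, and let $X$ be a compact nonsingular real algebraic variety of dimension $n$. For a smooth map $f:X\to\sph^n$, the following assertions are equivalent:
\begin{itemize}
\item[$(\mathrm{i})$] $f$ can be approximated by regular maps in the $\mathscr{C}^\infty$ topology.
\item[$(\mathrm{ii})$] $f$ is homotopic to a regular map.
\item[$(\mathrm{iii})$] $f^*(\gen)\in H^n_{\alg}(X;\Z)$.
\end{itemize}
\end{corollary}

\begin{example}
Let $W$ be a connected nonsingular complex projective variety of dimension $m$, and let $X$ be the underlying real algebraic variety. A complexification of $X$ is $W\times\overline{W}$, and the cycle $\{x\}\times\overline{W}$ meets $X$ transversally at one point. Hence $\Alg(X)=\Z$. Every smooth map $X\to\sph^{2m}$ whose degree is divisible by $2^{\nu(m)}$ is thus a limit of regular maps. For $m=3,7,15,\ldots$, regular maps are dense in $\mathscr{C}^\infty(X,\sph^{2m})$. \bs
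\end{example}

\begin{remark}
When $\nu(m)>0$, we do not claim that it is the least possible exponent in Theorems \ref{thm:rho} and \ref{thm:main}, and we do not determine the integer $j$ for a given variety. \bs
\end{remark}

\subsection{Pontryagin numbers and the conjecture of Bochnak and Kucharz}

Let $\Sigma$ be a compact connected oriented smooth manifold of dimension $4k\geq4$. Denote by $p(\Sigma)$ the greatest common divisor of its Pontryagin numbers, with $p(\Sigma):=0$ if they all vanish. We orient each algebraic model of $\Sigma$ by means of a diffeomorphism with $\Sigma$.

\begin{proposition}\label{prop:pontryagin}
Let $X$ be any algebraic model of $\Sigma$. Every smooth map $X\to\sph^{4k}$ whose degree is a multiple of $2^{2\alpha(k)-1}p(\Sigma)$ can be approximated by regular maps in the $\mathscr{C}^\infty$ topology.
\end{proposition}
\begin{proof}
The restriction of the tangent bundle of $V$ to $X$ is $TX\otimes\C$. Hence $p_i(X)=(-1)^ic_{2i}(TV)|_X$ for all $i$. By (F2), every product of Pontryagin classes of total degree $4k$ belongs to $H^{4k}_{\alg}(X;\Z)$. Therefore $p(\Sigma)\in\Alg(X)$. Since
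\[
\nu(2k)=2\alpha(2k+1)-3=2\alpha(k)-1,
\]
the assertion follows from Theorem~\ref{thm:main}, Hopf's theorem and (F1).
\end{proof}

The implication $(\mathrm{i})\Rightarrow(\mathrm{iii})$ below is \cite[Conjecture~3]{BK22}.

\begin{theorem}\label{thm:conjecture}
Let $\Sigma$ be a compact connected oriented smooth manifold of dimension $4k\geq4$. The following assertions are equivalent:
\begin{itemize}
\item[$(\mathrm{i})$] $\Sigma$ has an algebraic model $X$ such that every regular map $X\to\sph^{4k}$ is null homotopic.
\item[$(\mathrm{ii})$] All the Pontryagin numbers of $\Sigma$ vanish.
\item[$(\mathrm{iii})$] $\Sigma\sqcup\Sigma$ is an oriented boundary.
\end{itemize}
\end{theorem}
\begin{proof}
If $p(\Sigma)\neq0$, then by Proposition~\ref{prop:pontryagin} every algebraic model of $\Sigma$ has a regular map of nonzero degree into $\sph^{4k}$. This proves $(\mathrm{i})\Rightarrow(\mathrm{ii})$. The Stiefel--Whitney numbers of $\Sigma\sqcup\Sigma$ always vanish, so $(\mathrm{ii})\Rightarrow(\mathrm{iii})$ follows from (F4). Finally, $(\mathrm{iii})\Rightarrow(\mathrm{i})$ is the known result \cite[Theorem~1.10]{BK22}.
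\end{proof}

\subsection{Varieties of arbitrary dimension}

We now drop Assumption~\ref{ass:X}, and use vector bundles in place of cycles. For each $d\in\Z$, let $\phi_d:\sph^{2m}\to\sph^{2m}$ be a continuous map of degree $d$. By Bott's theorems, there is a complex vector bundle $\mathcal{B}$ of rank $m$ on $\sph^{2m}$ with $c_m(\mathcal{B})=(m-1)!\,\gen$. Its reduced class $\widetilde{\mathcal{B}}$ generates $\widetilde{K}(\sph^{2m})$, and $\mathrm{ch}(\widetilde{\mathcal{B}})=\pm\gen$, see \cite{Husemoller}.

\begin{proposition}\label{prop:bundle}
Let $X$ be a compact real algebraic variety, possibly singular, and let $f:X\to\sph^{2m}$ be a continuous map. If $f^*\mathcal{B}$ is isomorphic to an algebraic bundle, then $\phi_d\circ f$ is homotopic to a regular map for $d=2^{\nu(m)}(m-1)!$.
\end{proposition}
\begin{proof}
We begin with a general construction. Let $E$ be a complex vector bundle of rank $m$ with a Hermitian metric $\langle\cdot,\cdot\rangle$, linear in the first argument. Let $\sigma,e_1,\ldots,e_m$ be continuous sections such that $\sigma$ and $\epsilon:=e_1\wedge\cdots\wedge e_m$ have no common zero. Let $\epsilon_i$ be obtained from $\epsilon$ by replacing $e_i$ with $\sigma$. Using the induced metric on $\bigwedge^mE$, set
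\[
\Delta:=|\sigma|^2+|\epsilon|^2,\qquad u:=\frac{|\sigma|^2}{\Delta},\qquad z_i:=\langle\epsilon_i,\epsilon\rangle,\qquad w_i:=\frac{\langle e_i,\sigma\rangle}{\Delta^2}.
\]
Cramer's rule gives $\epsilon\otimes\sigma=\sum_i\epsilon_i\otimes e_i$, and hence
\begin{equation}\label{eq:cramer}
\textstyle|\epsilon|^2\sigma=\sum_{i=1}^mz_ie_i.
\end{equation}
It follows that $z\cdot w=|\epsilon|^2|\sigma|^2\Delta^{-2}=u(1-u)$. Thus $(u,z,w)$ is a continuous map into $Q$, which depends continuously on the sections and on the metric. The preimage of $\Lambda$ is the zero set of $\sigma$.

Apply this construction to $\mathcal{B}$, with any metric. Choose $\sigma$ vanishing only at $N$, which is possible because $\mathcal{B}$ is trivial on the complement of $N$. Choose sections $e_1,\ldots,e_m$ forming a frame near $N$. We obtain a map $g_0:\sph^{2m}\to Q$ with $g_0^{-1}(\Lambda)=\{N\}$. By \eqref{eq:cramer}, the local degree of $z$ at $N$ is the index of $\sigma$. Hence $g_0^*(\kappa)=c_m(\mathcal{B})=(m-1)!\,\gen$. If $\rho$ is the map of Theorem~\ref{thm:rho}, then $\rho\circ g_0$ has degree $d$, so it is homotopic to $\phi_d$.

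Identify $f^*\mathcal{B}$ with an algebraic subbundle $E$ of $X\times\C^\ell$. With the pulled-back sections and metric, the construction gives $g_0\circ f$. Replace the metric with the one induced by $\C^\ell$ and, using (F3), replace the sections with regular sections close to them. The construction now gives a regular map $g:X\to Q$. Since $X$ is compact, if the approximation is close enough, then $\sigma$ and $\epsilon$ have no common zero along the linear interpolation of the sections. Interpolating the metrics as well, we obtain a homotopy between $g$ and $g_0\circ f$. Hence the regular map $\rho\circ g$ is homotopic to $\phi_d\circ f$.
\end{proof}

\begin{theorem}\label{thm:rational}
Let $X$ be a compact nonsingular real algebraic variety of any dimension, and let $f:X\to\sph^{2m}$ be a continuous map. The following assertions are equivalent:
\begin{itemize}
\item[$(\mathrm{i})$] For some $d\neq0$, the map $\phi_d\circ f$ is a uniform limit of regular maps.
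\item[$(\mathrm{ii})$] For some $d\neq0$, the map $\phi_d\circ f$ is homotopic to a regular map.
\item[$(\mathrm{iii})$] For some $d\neq0$, the class $d\,f^*(\gen)$ belongs to $H^{2m}_{\alg}(X;\Z)$.
\end{itemize}
\end{theorem}
\begin{proof}
The equivalence of (i) and (ii) is (F1). Since $(\phi_d\circ f)^*(\gen)=d\,f^*(\gen)$, the implication $(\mathrm{ii})\Rightarrow(\mathrm{iii})$ follows from \eqref{eq:obstruction}.

Assume (iii). By (F2), there exist $\eta\in K_0(V)$ and an integer $a\neq0$ such that
\[
\mathrm{ch}(\eta|_X)=a\,\mathrm{ch}(f^*\widetilde{\mathcal{B}})\quad\text{in $H^*(X;\Q)$.}
\]
The kernel of the Chern character on $K(X)$ is the torsion subgroup. After multiplying $\eta$ and $a$ by a positive integer, we may therefore assume that
\[
\eta|_X=a\,f^*\widetilde{\mathcal{B}}=(\phi_a\circ f)^*\widetilde{\mathcal{B}}.
\]
Since $V$ is affine, $\eta$ is the difference between the image of an idempotent matrix over $\C[V]$ and a trivial bundle. Hence $(\phi_a\circ f)^*\mathcal{B}$ is stably equivalent to an algebraic bundle on $X$, and by (F3) it is isomorphic to one. Proposition~\ref{prop:bundle}, applied to $\phi_a\circ f$, gives (ii) with $d=2^{\nu(m)}(m-1)!\,a$.
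\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
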